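\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Coroll}[theoremalph]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\def\RR{{\mathbb R}}\def\ZZ{{\mathbb Z}}
\def\cO{{\cal O}}\def\cP{{\cal P}}\def\cT{{\cal T}}\def\cZ{{\cal Z}}\def\cL{{\cal L}}
\newcommand{\id}{\operatorname{Id}}

\begin{document}

\title{Stable counterexamples to the Seifert conjecture:\\ open sets of flows without periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on any closed manifold of large dimension, every homotopy class of non-singular vector fields contains a non-empty $C^r$-open set of vector fields which have no periodic orbit at all. This holds for every large $r$, including $r=\infty$, and applies in particular to odd-dimensional spheres. Hence, in large dimension, a generic smooth vector field has a compact orbit if and only if the Euler characteristic forces a singularity.

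The proof builds an aperiodic plug which traps an open set of orbits and keeps both properties after perturbation. The dynamics inside the plug simulates itself at smaller and smaller scales, and cancels the perturbation from one scale to the next.
\end{abstract}

\section{Introduction}

Let $X$ be a vector field on a closed connected manifold $M$. Its compact orbits are its singularities and its periodic orbits, and the qualitative theory of typical flows is built on them. The density conjecture of Palis~\cite{Pa}, for instance, predicts that any vector field can be approximated by one which is hyperbolic or exhibits a homoclinic tangency, a heterodimensional cycle or a singular cycle. Each alternative requires a compact orbit.

Recurrence without compact orbits is usually expected to be exceptional. This is what happens in the work of Crovisier and Yang on that conjecture~\cite{CY1,CY2}. Their stable manifold theorem for $C^2$ flows with an index-$1$ singular dominated splitting has a single aperiodic obstruction, an irrational flow on a $2$-torus, and it does not occur generically. Behind this program lies a basic question: \emph{does a $C^r$-generic vector field have at least one compact orbit?} Pugh's closing lemma~\cite{Pu} gives a positive answer for $r=1$. In this paper we give a negative answer for large $r$.

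\begin{Definition}
A vector field is \emph{aperiodic} if it has neither a singularity nor a periodic orbit. It is \emph{$C^r$-stably aperiodic} if all the vector fields in some $C^r$-neighborhood of it are aperiodic.
\end{Definition}

\begin{theoremalph}\label{t.A}
There exist integers $d_0,r_0$ with the following property. On any closed manifold of dimension at least $d_0$, every non-singular vector field is homotopic, through non-singular vector fields, to a $C^\infty$ vector field which is $C^{r_0}$-stably aperiodic.
\end{theoremalph}

The proof gives $r_0=3001$ and $d_0=10^6$; these values have not been optimized. Together with the Poincar\'e--Hopf theorem and its converse, Theorem~\ref{t.A} answers the question completely in this range.

\begin{Coroll}\label{c.B}
Assume that $\dim M\ge d_0$ and $r_0\le r\le\infty$. The vector fields having a compact orbit are dense among the $C^r$ vector fields on $M$ if and only if the Euler characteristic of $M$ is non-zero.
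\end{Coroll}

In the open sets given by Theorem~\ref{t.A}, none of the alternatives of the density conjecture occurs. Moreover no recurrent orbit whatsoever can be closed by a small perturbation, so the closing problem~\cite[Problem 10]{Sm} for flows has a negative answer at every non-wandering point.

The main step is the construction of a plug.

\begin{theoremalph}\label{t.C}
For every large $k$ there exist a $C^\infty$ vector field $Y$ on a cylinder $\mathbb D^k\times[-u_0,u_0]$ and a non-empty open subset $O$ of its bottom face such that:
\begin{itemize}
\item[--] $Y$ coincides with the vertical field $\partial_u$ near the boundary, and is nowhere a non-positive multiple of $\partial_u$;
\item[--] for any vector field $C^{r_0}$-close to $Y$, the cylinder contains no periodic orbit, and it contains the whole forward orbit of each point of $O$.
\end{itemize}
\end{theoremalph}

Seifert~\cite{Se} proved that the vector fields close to the Hopf field on $S^3$ have a periodic orbit, and asked whether all non-singular ones do. Aperiodic vector fields were built with plugs by Wilson~\cite{Wi} in dimension at least four, and by Schweitzer~\cite{Sc}, Harrison~\cite{Ha} and K.~Kuperberg~\cite{Ku} in dimension three. These constructions rest on exact conditions, such as an irrational rotation number or a degenerate contact. Hurder and Rechtman~\cite{HR} showed that Kuperberg flows can be deformed into flows with positive entropy by arbitrarily small perturbations. Obstructions to smooth closing were found by Gutierrez~\cite{Gu} on a non-compact surface and by Herman~\cite{He} for Hamiltonian perturbations. In the opposite direction, smooth closing lemmas hold for three-dimensional Reeb flows~\cite{Ir} and Hamiltonian surface maps~\cite{AI}; see~\cite{Hu} for a recent account. To our knowledge, no aperiodic vector field on a closed manifold was known to remain so under all smooth perturbations. Our method says nothing about dimension three or about the $C^2$-topology.

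The shape of our plug is that of Schweitzer's, with the Denjoy flow replaced by the suspension of a finite machine acting on real registers. The machine runs a program which simulates the same machine at a smaller scale. Thus the period of a periodic orbit could be decreased indefinitely. Three points have to be settled: the perturbation must not grow when one passes to the next scale (Sections~\ref{s.cancel} and~\ref{s.renorm}); every orbit which stays in the machine must be a simulation (Section~\ref{s.aperiodic}); and the machine must be deterministic, so that an open set can be trapped (Section~\ref{ss.routines}).

Several ideas are borrowed from other subjects. Self-simulation as a source of stability and of aperiodicity is due to G\'acs~\cite{Ga} and to Durand, Romashchenko and Shen~\cite{DRS}. Machines were realized as smooth maps by Moore~\cite{Mo}. Canceling an unknown systematic error by repeating it in different frames is the principle of dynamical decoupling~\cite{VK,KV}. We also use the commutator technique of Ben-Or and Cleve~\cite{BC} and Prouhet's partition by sums of digits~\cite{Wr}.

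\section{Machines and fibered systems}\label{s.machines}

\noindent{\bf Choice of constants.}
We set $r=3000$, $r_0=r+1$ and $D=31r$. We will choose a large integer $p$, and afterwards a large power $n$ of $4^p$. We put
\begin{gather*}
N=n^{30},\qquad t=1/N,\qquad \nu=n^{-2},\qquad \vartheta=n^{-20},\\
\eta=n^{-1/p},\qquad \Lambda=64/\eta,\qquad \varepsilon=N^{-p},\qquad\beta=n^{-r}.
\end{gather*}
The letter $C$ denotes constants which do not depend on $n$. The letter $c$, in an exponent, denotes constants which depend \emph{neither on $n$ nor on $p$}. With $\varsigma=4^{-p}$, we define
\begin{equation}\label{e.kappa}
\kappa(y)=\sum_{s=0}^{2p-1}(-1)^{s+1}\binom{2p-1}{s}\frac{\varsigma y}{1-s\varsigma y}
=\frac{(2p-1)!\,(\varsigma y)^{2p}}{\prod_{s=0}^{2p-1}(1-s\varsigma y)}.
\end{equation}
Thus $C^{-1}y^{2p}\le\kappa(y)\le Cy^{2p}$ on $[-1,1]$.

\subsection{Instructions and programs}

We work in $\RR^m$, $m=2D+44$, with the sup norm, and we set $Q=[-\eta,\eta]^m$. The coordinates are called \emph{registers}. They consist of:
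\begin{itemize}
\item[--] the \emph{counters}: the \emph{address} $j=(j_0,\dots,j_D)$, the \emph{buffer} $B=(B_0,\dots,B_D)$, thirty \emph{loop counters}, and one counter $H$;
\item[--] three \emph{helpers};
\item[--] four \emph{witnesses}, grouped in two ordered pairs $E_1,E_2$;
\item[--] four \emph{mirrors}.
\end{itemize}
The involution $\sigma$ exchanges each witness with a mirror and fixes the other registers. The components of $j$ and $B$ are called \emph{digits}.

A \emph{configuration} $q$ consists of a value in $\{0,\dots,n\}$ for each counter and of a \emph{mode} $\alpha\in\{1,2\}$. We denote by $[q]\in\RR^m$ the vector whose entry at a counter is $8$ times the value of that counter, the other entries being $0$. A pair $(q,x)$ should be thought of as the point $[q]+x$.

An \emph{instruction} acts on $q$ and on $x\in\RR^m$. What is not mentioned is unchanged.
\begin{enumerate}
\item \emph{Affine instructions} replace $x_i$ by one of $-x_i$, $2^{\pm1}x_i$, $3^{\pm1}x_i$, $x_i\pm t$, or by $x_i\pm x_k$, where $k\neq i$ and one of $i,k$ is a helper. They are allowed in mode $\alpha$ only if they involve no register of $\sigma E_\alpha$.
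\item \emph{M\"obius instructions} $M_i^\pm$ replace $x_i$ by $x_i/(1\mp x_i)$, where $i$ is not a mirror.
\item \emph{Records} have a witness $f$ as target. The record $K_{i,f}$, where $i\ne f$ is not a mirror, adds $\kappa(x_i)$ to $x_f$. The \emph{scan} adds $\sum\kappa(x_i)$ to $x_f$, the sum being over all $i\notin\sigma E_\alpha\cup\{f\}$, and then switches the mode. These registers $i$ are said to be \emph{read}.
\item \emph{Zooms} replace $H$ by an arbitrary value $H^+$, and $x_H$ by $\Lambda^{\pm1}(x_H+8H)-8H^+$.
\item \emph{Moves} add $\pm1$ to a counter which is not a digit of $j$, or switch the mode, or replace $B$ by $J_0^{\pm1}(B)$ or $J_1^{\pm1}(B)$.
\item \emph{Questions} change nothing. They ask whether a given counter, which is not a digit of $j$, equals $0$, $1$ or $n$; whether $\alpha=1$; or whether a given bit of the code of $I(B)$ equals $1$. There are also two \emph{constant} questions, with answers ``yes'' and ``no''.
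\end{enumerate}
Here each instruction has received a non-zero binary code of a fixed length. This is possible since each additional bit creates only one additional instruction. For the moment $I,J_0,J_1$ are only names.

\begin{Definition}
A \emph{program} consists of a partial map $I$ from $\{0,\dots,n\}^{D+1}$ to the instructions, and of two partial injections $J_0,J_1$ of $\{0,\dots,n\}^{D+1}$. Where $I$ is undefined, its code is $0$.

The program defines a finite graph on the configurations. There is an \emph{edge} $a=(q,q^+)$ when $q^+$ is obtained from $q$ by executing the instruction $I(j)$ and replacing $j$ by $J_1(j)$ if $I(j)$ is a question with answer ``yes'', and by $J_0(j)$ otherwise. All these operations have to be defined and allowed. The \emph{type} of $a$ is its instruction, together with the answer for a question. We denote by $g_a$ the action on $x$.
\end{Definition}

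The machine is deterministic in the following sense: the point $[q^+]+g_a(x)$ and the new mode depend only on $(q,x)$, even for a zoom.

\subsection{Fibered systems}

For $e\colon Q\to\RR^m$ of class $C^r$ we set $\|e\|=\max_{l\le r}\eta^l\sup|D^le|$. A \emph{path} is a sequence $\omega=(\omega_k)$ of consecutive edges, indexed by a finite or infinite interval of $\ZZ$ containing $0$. The shift is denoted by $S$.

\begin{Definition}
A \emph{fibered system} associates to each path $\omega$ a $C^r$ map $F_\omega=g_{\omega_0}\circ(\id+e_\omega)$ on $Q$, in such a way that
\begin{equation}\label{e.var}
\sup|e_\omega-e_{\omega'}|\le\varepsilon\beta^{k+1}\quad\text{whenever $\omega,\omega'$ are defined and agree on $[-k,k]$.}
\end{equation}
Its \emph{size} is $\sup_\omega\|e_\omega\|$. It is \emph{causal} if $F_\omega$ depends only on $(\omega_k)_{k\le0}$. An \emph{orbit} above $\omega$ is a sequence $(x_k)$ in $Q$, with the same indices as $\omega$, such that $x_{k+1}=F_{S^k\omega}(x_k)$.
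\end{Definition}

Sections~\ref{s.cancel} to~\ref{s.aperiodic} are devoted to the proof of the next result.

\begin{Theorem}\label{t.machine}
There exist $p$, $n$, a program and a configuration $q_*$ such that:
\begin{enumerate}
\item If $\omega$ is a bi-infinite path and if points $x_k\in Q$ satisfy $|x_{k+1}-g_{\omega_k}(x_k)|\le N^{-10}$ for all $k\in\ZZ$, then they all belong to $\frac12Q$.
\item A fibered system of size at most $\varepsilon$ has no orbit above a periodic bi-infinite path.
\item If moreover it is causal, then any $x_0\in\frac12Q$ has arbitrarily long orbits contained in $\frac12Q$, above paths which start at $q_*$.
\end{enumerate}
\end{Theorem}

\section{Cancellation of errors}\label{s.cancel}

This section is algebraic and does not involve $n$ or $p$. The coordinates are denoted by $\zeta_i$. We fix a pair $E$ of registers and set $\cO=\ZZ[1/6]$.

\subsection{Words and their errors}

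Let $G$ be the group generated by the maps $\zeta_i\mapsto a\zeta_i+b$, with $a\in\cO^\times$ and $b\in\cO$, and by the \emph{shears} $\zeta_i\mapsto\zeta_i+b\zeta_k$, with $b\in\cO$ and $i,k\notin E$. We denote by $R_i$, $D_{\lambda,i}$, $T_i^b$, $U_i$ the maps which replace $\zeta_i$ by $-\zeta_i$, $\lambda\zeta_i$, $\zeta_i+b$, $\zeta_i/(1-\zeta_i)$.

Let $V_2$ be the space of polynomial vector fields of degree at most $2$. Let $V\supset V_2$ be the space of analytic vector fields, defined near $0$, whose $k$-th component is, for each $k$, a polynomial of degree at most $2$ in $\zeta_k$ (with coefficients depending on the other variables). Pull-back by affine maps preserves $V_2$. Pull-back by M\"obius maps of one coordinate preserves $V$, when it is defined.

We consider a set of \emph{states} and a collection of \emph{letters}. A letter $w$ has an initial state, a final state, a domain, a \emph{value}, which is a map, and an \emph{error} $e(w)$, which is a vector field on the domain. There are four kinds of letters.
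\begin{itemize}
\item[--] At each state, \emph{affine letters}, with domain $\RR^m$ and errors in $V_2$. Their values form a finite symmetric generating set of $G$, which contains the $R_i$ and $T_i^1$, and they generate the maps of one coordinate without using shears.
\item[--] At each state, letters with values $U_i$, domain $\{|\zeta|<1/3\}$ and errors in $V$.
\item[--] \emph{Idle letters}, with value $\id$, the same domain and errors in $V$.
\item[--] Pairs of \emph{transitions} $\tau,\bar\tau$, going back and forth between two states, with value $\id$, a cube centered at $0$ as domain, and errors in $V_2$.
\end{itemize}
Only transitions change the state. Words are read from left to right. A word is defined at a point if each of its letters is applied inside its domain. Its value is the composition of the values, and its error is given by
$$e(ww')=e(w)+g^*e(w'),\qquad\text{where $g$ is the value of $w$.}$$
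This is the first-order effect of replacing each value $g$ by $g\circ(\id+e)$. A \emph{null word} is a word defined near $0$, with value $\id$, which returns to its initial state.

\begin{Proposition}\label{p.correct}
For each state $b$ there is $h_b\in V_2$, given by a linear formula (independent of $E$) in the errors of the letters $R_i,T_i^1$ at $b$, with the following property.

Let $w$ be a word of affine letters, or a single letter of another kind, going from $b$ to $b'$ with value $g$. Then there is a null word $Z$ such that, whatever the errors of the letters are,
$$e(Zw)=g^*h_{b'}-h_b.$$
If $g$ is affine, one can instead obtain this equality for a word $wZ$.
\end{Proposition}

The word $Z$ uses only affine letters, the $U_i$, and $w$ and its partner if $w$ is idle or a transition. Its construction is the same for all states, and depends on a pair of transitions only through their domain.

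\subsection{The errors of null words}

We fix a state. The error of a null word is a linear function of the errors of the letters, with values in the germs of vector fields at $0$. Let $\cZ$ be the set of those functions which take their values in $V$, and let $\cZ_2$ be the set of those with values in $V_2$. Both are stable under addition.

\begin{Lemma}\label{l.group}
$\cZ$ is a group.
\end{Lemma}
\begin{proof}
In one variable, let $P=1+R^*$ and $\varphi(\zeta)=\lambda/(1-\zeta)=\lambda(1+U(\zeta))$, where $\lambda$ is a small power of $2$. The operator $P$ kills $\partial$ and $\zeta^2\partial$ and doubles $\zeta\partial$, and $\varphi^*(\zeta\partial)=(1-\zeta)\partial$. Hence $2P+P\varphi^*P=0$ on the fields of degree at most $2$. This operator is a sum of eight pull-backs, one of which is by the identity.

Applied to the coordinate $k$, it kills the $k$-th component of any element of $V$, and a component which vanishes identically remains zero. Taking the product over $k$, we get a finite family $\Phi$ of maps such that $\sum_{\phi\in\Phi}\phi^*=-\id$ on $V$. Let $w_\phi$ and $\bar w_\phi$ be the natural words for $\phi$ and $\phi^{-1}$, where $U^{-1}=RUR$. The null word $Z_0=\prod w_\phi\bar w_\phi$ has its error in $V$, and is defined on $\{|\zeta|<1/10\}$ for every small $\lambda$.

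Let $Z$ be a null word with error in $V$. Choose $\lambda$ so small that $ZZ_0$ is defined on a cube containing all the points $\phi(0)$. The error of $\prod w_\phi ZZ_0\bar w_\phi$ is $e(Z_0)-e(ZZ_0)=-e(Z)$.
\end{proof}

The \emph{weight} of a monomial field $\zeta^{a}\partial_i$ is the vector $\mu\in\ZZ^m$ obtained by subtracting $1$ from the $i$-th entry of the multi-index $a$. Thus $D_{\lambda,k}^*$ multiplies it by $\lambda^{\mu_k}$. In $V_2$ one has $\mu_k\in\{-1,0,1,2\}$, and each non-zero weight has an entry $\pm1$. The weight $0$ corresponds to the fields $\zeta_k\partial_k$.

\begin{Lemma}\label{l.operations}
\begin{enumerate}
\item Let $z\in\cZ$, let $k$ be a register, and let $X$ be a $3\times3$ matrix over $\cO$, acting on the coefficients of $\partial_k,\zeta_k\partial_k,\zeta_k^2\partial_k$. There is $z'\in\cZ$ such that $z'_k=Xz_k$, and $z'_l=0$ for each $l$ such that $z_l=0$.
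\item $\cZ_2$ is a $G$-invariant $\cO$-module, and contains the weight components of its elements.
\end{enumerate}
\end{Lemma}
\begin{proof}
If $w,\bar w$ have values $\phi,\phi^{-1}$, then $e(wZ\bar w)-e(w\bar w)=\phi^*e(Z)$. So $\cZ$ is invariant under $R_k^*$, $D_{2,k}^{*\pm1}$, $D_{3,k}^{*\pm1}$ and $U_k^*$. A given element can also be pulled back by $T_k^a$, if $a$ is a small enough power of $2$. Moreover $\cZ_2$ is invariant under the shears.

We omit the index $k$. The operator $1-R^*$ kills the weights with $\mu_k$ even. On the weights with $\mu_k=\pm1$, the operators
$$1-R^*,\quad D_2^*+D_2^{*-1}-2,\quad D_3^*+D_3^{*-1}-2,\quad D_2^*-D_2^{*-1}$$
are equal to $2$, $1/2$, $4/3$ and $\pm3/2$. Hence the ring they generate contains all the $\cO$-multiples of the projections $\pi_\pm$ on $\{\mu_k=\pm1\}$.

(1) The matrices $X$ for which the statement holds form a ring. It contains $\cO\pi_\pm$, $\pi_0=1-\pi_+-\pi_-$ and $U^*$. The $\partial$-coefficients of $(T^a)^*(\zeta\partial)$ and $(T^a)^*(\zeta^2\partial)$ are the units $a$ and $a^2$, and the three coefficients of $U^*\partial=(1-\zeta)^2\partial$ are units. Composing with the projections gives every $\cO$-multiple of every elementary matrix.

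(2) On $\{\mu_k=\pm1\}$ we can multiply by $\cO$, and separate the values of any other entry $\mu_l$: the values $0$ and $2$ are separated by $D_{2,l}^*-1$. This treats the non-zero weights. If $\sum\ell_k\zeta_k\partial_k\in\cZ_2$, a small translation gives $\ell_k\partial_k\in\cZ_2$, and then (1) gives $\cO\ell_k\zeta_k\partial_k\subset\cZ_2$. Finally, for $z$ of pure weight, the terms of order $0,1,2$ in $a$ of $(T_k^a)^*z$ have distinct weights. So they belong to $\cZ_2$, which is therefore invariant under all the translations of $G$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.correct}}

We have to prove that $e(w)-(g^*h_{b'}-h_b)$ belongs to $\cZ$. For idle letters this holds by definition. The last sentence of the proposition will follow from the $G$-invariance of $\cZ_2$ and, for transitions, from the symmetry between the two states.

\paragraph{\it (a) Affine maps.}
We compute modulo $\cZ_2$. The error of an affine word then depends only on its value. For each weight $\mu\ne0$, choose $k$ with $\mu_k$ odd and set $h_\mu=-\frac12e(R_k)_\mu$. After subtracting $g^*h-h$ from each $e(g)$, we have $e(R_k)_\mu=0$. A diagonal map $d$ commutes with $R_k$, which gives $2e(d)_\mu=0$. Hence $e(d)=\sum\ell_k(d)\zeta_k\partial_k$.

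The relation $d\circ T_k^b=T_k^{d_kb}\circ d$ gives
$$e(T_k^b)+b\,\ell_k(d)\partial_k=d^*e(T_k^{d_kb}).$$
Take $d=2\id$ and use $e(T_k^{2b})=e(T_k^b)+(T_k^b)^*e(T_k^b)$. The quadratic part of $e(T_k^b)$ is equal to four times itself, so it vanishes. The linear part is then equal to twice itself, so it vanishes too. Thus $e(T_k^b)$ is a constant field, additive in $b$. For general $d$, the relation now shows that $\ell_k(d)\partial_k=0$ and that $e(T_k^1)=c_k\partial_k$ for some coefficient $c_k$. By Lemma~\ref{l.operations} we get $e(d)=0$. Adding $\sum c_k\zeta_k\partial_k$ to $h$, we obtain $e=0$ on all the translations and diagonal maps. This defines $h_b$.

A shear $g$ commutes with $-\id$, so $e(g)$ is linear, say $e(g)=\sum\ell_{il}\zeta_l\partial_i$. Since $g$ normalizes the translations, $e(g)$ is invariant under them, so $\ell_{il}\partial_i=0$. By Lemma~\ref{l.operations}, $\ell_{il}\zeta_i\partial_i=0$. If $i\neq l$ are outside $E$, pulling back by a shear gives $\ell_{il}\zeta_l\partial_i=0$. If $i\ne l$ and one of them is in $E$, the same holds because $g$ commutes with the corresponding flip. Hence $e(g)=0$.

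From now on we subtract $g^*h_{b'}-h_b$ from all errors. This does not change the errors of null words. By what precedes, we may use affine maps as if they had no error: the correcting null word is inserted on the side where the point is near $0$.

\paragraph{\it (b) Transitions.}
Let $g$ be the identity, a flip or a small translation. The null word $\tau g\bar\tau g^{-1}$ shows that $e(\tau)+g^*e(\bar\tau)\in\cZ_2$. So $(g^*-1)e(\bar\tau)\in\cZ_2$. By Lemma~\ref{l.operations}, the flips give the components of non-zero weight of $e(\bar\tau)$, and the translations give the remaining one. Hence $e(\bar\tau)$ and $e(\tau)$ belong to $\cZ_2$.

\paragraph{\it (c) The maps $U_i$.}
Let $u=e(U_i)$. In the coordinate $i$ we have the relations
$$U\circ A_1=A_2\circ U,\qquad U\circ D_2=D_2\circ U^2,$$
where $A_1(\zeta)=(1+3\zeta)/4$ and $A_2(\zeta)=(1+4\zeta)/3$. All these words are defined near $0$. Completing both sides to null words in the same way, we find that $(A_1^*-1)u$ and $(D_2^*-1-U^*)u$ belong to $\cZ$.

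Write the $i$-th component of $u$ as $u_-+u_0\zeta_i+u_+\zeta_i^2$. In the $i$-th component of the first element, the coefficient of $\zeta_i^2$ is $-u_+/4$. In that of the second, the coefficients of $1$ and $\zeta_i$ are $-3u_-/2$ and $2u_--u_0$. By Lemma~\ref{l.operations}, some element of $\cZ$ has the same $i$-th component as $u$. Putting a null word before $U_i$, we can thus assume that this component vanishes.

For $k\ne i$, the map $U_i$ commutes with $R_k$ and $T_k^a$. So $(R_k^*-1)u$ and $((T_k^a)^*-1)u$ belong to $\cZ$ when $a$ is a small power of $2$. Their $k$-th components determine that of $u$ over $\cO$. Hence we can remove the $k$-th component of $u$, and the components which already vanish remain zero. We conclude by treating the registers one after the other. \qed

\section{A program which simulates itself}\label{s.program}

We first describe the program as a \emph{flowchart}. This is a finite directed graph whose nodes carry instructions and whose arrows have a color: $1$ after a positive answer, $0$ otherwise. At most one arrow of each color leaves a node, and at most one of each color enters it. Constant questions are inserted whenever this condition requires it. A \emph{guard} is a question with only one outgoing arrow. Addresses will be assigned in Section~\ref{ss.addresses}.

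The flowchart has two halves, one for each pair $E=(f,f')\in\{E_1,E_2\}$. The \emph{value} of a piece of path is the composition of its maps $g_a$, \emph{records being replaced by the identity}. It is written in the coordinates $\zeta=x/t$.

\subsection{Loops, checkpoints and pulses}

\begin{itemize}
\item[--] The \emph{loop} $L_i^\pm$ executes $M_i^\pm$ exactly $N$ times, by means of the thirty loop counters, which start and end at $0$. It then executes $K_{i,f}$, or $K_{f,f'}$ if $i=f$. Its value is $U_i^{\pm1}$.
\item[--] The \emph{probe} of $i$ is $L_i^+L_i^-L_i^-L_i^+$.
\item[--] The \emph{checkpoint} $\chi$ probes the three witnesses different from $f$, executes two scans with target $f$, and probes $f$. Its value is $\id$.
\item[--] The \emph{pulse} starts with $H=0$. It multiplies $x_H$ by $8N/(a_2\Lambda)$ through successive doublings, executes the zoom with factor $\Lambda$, then $K_{H,f}$, and divides $x_H$ by $8N/a_2$ through successive halvings. Here $a_2$ is a small power of $2$, chosen below. If the new value of $H$ is $b$, the value of the pulse is $\zeta_H\mapsto\zeta_H-a_2b$.
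\end{itemize}

We apply Section~\ref{s.cancel}. A state is a value of $(B,H)$, the loop counters being $0$ and the mode being $1$. The affine letters are the affine instructions, except for the shears which involve $E$; those which involve $\sigma E_1$ are placed between two switches of the mode. The letter $U_i$ is $\chi L_i^+\chi$ if $i$ is not a mirror. For a mirror, it is the letter of a helper, conjugated by an affine word which exchanges the two registers. The idle letters are $\chi$ and the questions, and the transitions are the moves of $B$ and $H$.

Proposition~\ref{p.correct} gives \emph{corrected letters} for the following: the flips, the maps $D_{2,i}^{\pm1}$ and $D_{3,i}^{\pm1}$, the exchanges of registers outside $E$, the shears with coefficient $\pm1$ or $\pm\frac12$, the $U_i$, the idle letters and the moves. We end each of them with a corrected checkpoint. They are all defined on a cube $\{|\zeta|<\delta_0\}$. We fix a power $a_0$ of $2$ much smaller than $\delta_0$, and also correct the translations by $a_0$ of the helpers (null word before) and by $-a_0$ (null word after).

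\begin{Lemma}\label{l.linear}
There is $\delta_1>0$ with the following property. Let $\lambda$ be a dyadic number with $O(\log n)$ digits and $|\lambda|\le\delta_1$. A shear with coefficient $\lambda$, or a translation by $\lambda$ of a register outside $E$, is a product of $n^{o(1)}$ corrected letters. This product is defined on $\{|\zeta|<\delta_1\}$, and its partial products and their inverses are uniformly bounded affine maps.
\end{Lemma}
\begin{proof}
Using a helper as a third register, the shear with coefficient $2^{-k}$ is the commutator of shears with coefficients $2^{-\lceil k/2\rceil}$ and $2^{-\lfloor k/2\rfloor}$. By induction it is a product of $O(k^2)$ shears with coefficients $\pm\frac12$. A partial product involves at most three shears from each level of the induction, and their coefficients have a bounded sum. One then adds the digits of $\lambda$. A translation is the commutator of such a shear with the translation by $a_0$ of a helper.
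\end{proof}

\subsection{Routines}\label{ss.routines}

From now on, everything except the pulses and the null words $Z_b$ below is written with corrected letters, including the questions and the moves. The simulated machine will be stored as
$$\zeta=\nu\,\sigma([q]+\xi).$$

\paragraph{\it Testing a register.}
For $i\notin E$, the routine $\mathrm{Test}(i)$ multiplies $\zeta_i$ by $1/\nu$, applies $(U_i^2R_iU_i^2)^2$, and multiplies by $\nu$. Its value is $\id$, since $U^2RU^2=R$. It applies $U^2$ to both numbers $\pm\zeta_i/\nu$, so it meets a pole unless $|\zeta_i|<\nu/2$.

\paragraph{\it Deciding whether a simulated counter vanishes.}
For $b\in\{0,1\}$, let $\tau_b$ be the following piece: multiply $\zeta_H$ by $\vartheta$; add $a_2b$ to it; perform a pulse, immediately followed by a checkpoint and the correction of this checkpoint; guard $H=b$; divide $\zeta_H$ by $\vartheta$. We regard the pulse as an affine map with error in $V_2$. Then $\tau_b$ is a transition from $H=0$ to $H=b$, whose partner is the move which resets $H$. Its domain does not depend on $n$, nor on $a_2$ if $a_2$ is small. Let $Z_b$ be the null word, placed after $\tau_b$, given by Proposition~\ref{p.correct}.

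Let $a_1$ be a power of $2$ much smaller than the radii of the domains met so far. The map $\Gamma(y)=2y/(1+y/a_1)$ is equal to $D_2\circ U^{-1/a_1}$. Define $l$ by $2^l=1/(\nu\sqrt\eta)$. We have
$$\Gamma^l(y)=\frac{2^ly}{1+(2^l-1)y/a_1}.$$
So for $0\le k\le n$ and $|\xi|\le C\eta$, the point $\Gamma^l(\nu(8k+\xi))$ is $C\sqrt\eta$-close to $0$ if $k=0$, and to $a_1$ if $k\ge1$.

Let $M=4pr$. By Hermite interpolation there is a function $\phi(y)=\sum_{s=1}^{2M-1}c_s\,y/(1+sy)$ which is $O(y^M)$ at $0$ and $1+O((y-a_1)^M)$ at $a_1$. We round the $c_s$ to $O(\log n)$ binary digits. Then
\begin{equation}\label{e.hint}
\big|\phi\circ\Gamma^l(\nu(8k+\xi))-b\big|\le Cn^{-2r},\qquad\text{where }b=\min(k,1).
\end{equation}
We choose $a_2$ such that $a_2(1+\sum|c_s|)$ is much smaller than $a_1$. The routine $\mathrm{Ask}(i)$, for a counter $i\ne H$, is the following.
\begin{enumerate}
\item Apply $\Gamma^l$ to $\zeta_i$.
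\item Multiply $\zeta_H$ by $\vartheta$, then add $a_2\phi(\zeta_i)$ to it. Each term of $\phi$ is a shear conjugated by a power of $U_i$.
\item Perform a pulse, immediately followed by a checkpoint and the correction of this checkpoint. Branch according to $b=H\in\{0,1\}$; other values are excluded by a guard.
\item Add $a_2b-a_2\phi(\zeta_i)$ to $\zeta_H$, then divide it by $\vartheta$.
\item Apply $Z_b$, reset $H$ to $0$, apply $\Gamma^{-l}$ to $\zeta_i$, and return the answer $b$.
\end{enumerate}
For $i=H$, one exchanges $\zeta_H$ with a helper, applies the routine to this helper, and exchanges back. The value of $\mathrm{Ask}(i)$ is $\id$ for both answers.

\paragraph{\it Loading a counter.}
To \emph{load} the counter $i$ into $B_k$: as long as $\mathrm{Ask}(i)$ returns $1$, add $1$ to $B_k$ and subtract $8\nu$ from $\zeta_i$; then run $\mathrm{Test}(i)$. To \emph{unload} it: as long as $B_k\ne0$, subtract $1$ from $B_k$ and add $8\nu$ to $\zeta_i$. A single counter is loaded into $B_0$. The whole address, or the whole buffer, is loaded digit by digit into $B_0,\dots,B_D$.

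\paragraph{\it The main routine.}
The half of the flowchart which uses $E=E_\alpha$ simulates one edge in mode $\alpha$. It starts at a \emph{base node} $v_\alpha$.
\begin{enumerate}
\item Perform a checkpoint, then its correction. Load and unload each counter, and test each of the other registers outside $E$.
\item Load the address, determine $I(B)$ by asking the bits of its code, and unload. There is one branch for each instruction allowed in mode $\alpha$.
\item Execute this instruction on the simulated machine, as described below.
\item Load the address, replace $B$ by $J_0(B)$ or $J_1(B)$ according to the result of step 3, and unload.
\item Check by guards that the mode is $1$ and that all counters other than $j$ vanish. Perform a last checkpoint and go to $v_{\alpha^+}$, where $\alpha^+$ is the new simulated mode. The corrections of this checkpoint and of the constant question which follows it are placed before it.
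\end{enumerate}
In step 3, the simulated register $i$ is stored in $\zeta_{\sigma(i)}$. A counter involved in an instruction of the first three kinds is loaded while it is used. An affine instruction is given by a corrected letter or by Lemma~\ref{l.linear}. A M\"obius instruction is $U^{\pm1}$ conjugated by the multiplication by $1/\nu$. A record is executed term by term, each term of~\eqref{e.kappa} being a shear conjugated by a dilation and a power of $U$. None of these operations involves $E$. A zoom multiplies $\zeta_H$ by $\Lambda^{\pm1}$. For a move or a question, one loads the counter or the buffer concerned, performs the same move or question on $B_0$ or $B$, and unloads. The simulated mode is known from the half of the flowchart.

The flowchart has $n^{o(1)}$ nodes. It uses $I,J_0,J_1$ only through their names, so we are free to define them now.

\subsection{Addresses}\label{ss.addresses}

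A perturbation may depend on the address, whereas in Section~\ref{s.cancel} a letter must always have the same error. We therefore spread each arrow over many addresses. Two sets of addresses are \emph{equivalent} if, for any choice of $D$ digits, they have the same projection on these digits, counted with multiplicities.

\begin{Lemma}\label{l.prouhet}
There exist an integer $K=n^{o(1)}$, $K\ge1$, distinct addresses $v^-,v^+$ for each node $v$, and sets $X,Y,X',Y'$ of addresses for each arrow $v\to v'$, such that:
\begin{itemize}
\item[--] $|X|=|Y|=K+1$ and $|X'|=|Y'|=K$, with $v^+\in X$ and $v'^-\in Y$;
\item[--] once these two points are removed, all the sets are pairwise disjoint and contain no address of a node;
\item[--] the sets $X$ of two arrows with the same color are equivalent, and likewise for $Y,X',Y'$.
\end{itemize}
All these addresses are non-zero and their digits are at most $n^{o(1)}$.
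\end{Lemma}
\begin{proof}
Consider a product of $D+1$ alphabets, each identified with $\ZZ/L\ZZ$, and split it into $L$ classes according to the sum of the digits. Each class has $L^D$ elements and projects bijectively on any $D$ factors. So the classes are equivalent.

Let $P$ be twice the number of nodes, $L=P^D+1$ and $K=L^D-1$. The addresses $v^\pm$ are the points $(\ell,0,\dots,0)$, $1\le\ell\le P$. Take four such products, with first alphabet $\{0,\dots,L-1\}$; their other alphabets contain $0$ as neutral element and have no other symbol in common from one product to another. They correspond to the two colors and to the two roles $X,Y$. One takes the class which contains $v^+$, respectively $v'^-$.

Since $P^D$ divides $K$ and there are at most $P$ arrows, the sets $X'$ can be obtained from $K/P^D$ products of new alphabets of size $P$, by giving each arrow one class in each product. The same holds for $Y'$.
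\end{proof}

Let $\iota$ be the constant question ``no''. The address $v^-$ carries $\iota$ and leads to $v^+$. Consider an arrow $v\to v'$, where $v$ carries the instruction $g$. Let $\bar g$ be the inverse instruction, with $\bar g=g$ for records and questions. The arrow becomes a \emph{block}
$$v^+=x_0\xrightarrow{g}y_0\xrightarrow{\iota}x'_1\xrightarrow{\bar g}y'_1\xrightarrow{\iota}x_1\xrightarrow{g}y_1\to\cdots\to x_K\xrightarrow{g}y_K=v'^-,$$
which enumerates $X,Y,X',Y'$. The steps $g$ and $\bar g$ have the color of the arrow. The block has the same value, and the same effect on the counters and on the mode, as $g$. The \emph{base configuration} $o_\alpha$ has address $v_\alpha^+$, mode $1$ and all other counters $0$.

Finally, let $q_*$ be the configuration with mode $1$ and all counters $0$. Using new addresses, we add a path $w_*$ from $q_*$ to $o_1$. It multiplies every register by $t\nu/2$ through successive halvings (switching the mode when needed), and ends with the constant question ``yes''. No edge arrives at $q_*$. This defines $I$ and the injections $J_0,J_1$, hence the program.

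Each cycle of the flowchart which avoids the base nodes belongs to one of the counting loops above, and these terminate. Hence \emph{any bi-infinite path is a concatenation of runs of the main routine between base configurations}.

\subsection{The word of an edge}

Let $a=(q,q^+)$ be an edge, with modes $\alpha,\alpha^+$. We denote by $w(a)=a^0\cdots a^{L-1}$ the path from $o_\alpha$ to $o_{\alpha^+}$ along which each counter is loaded with its current simulated value, and along which $H$ alternates between $0$ and $b$ in the block of each zoom. The path $w(a)$ determines $a$, except for the value $H^+$ when $a$ is a zoom. Let $\Phi_s(\xi)$ be the image of $x=t\nu\sigma([q]+\xi)$ under the first $s$ maps of $w(a)$, records being replaced by the identity. By construction,
$$\Phi_L(\xi)=t\nu\sigma([q^+]+g_a(\xi)).$$
At a given step, a digit of the simulated address or buffer is a \emph{spectator} if it is not loaded, and is not being loaded or unloaded. Let $y$ be the vector of the current values of the spectators, multiplied by $8\nu$. Thus $|y|\le8/n$.

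\begin{Lemma}\label{l.frames}
\begin{enumerate}
\item $2\le L\le Nn^{1+o(1)}$, and at most $n^{1+o(1)}$ steps belong to pulses.
\item $\Phi_s$ is holomorphic on the complex polydisc of radius $3\eta$, where
$$|\Phi_s-z_s|\le\ell_s\qquad\text{and}\qquad\|(D\Phi_s)^{-1}\|\le Cn^{52}.$$
Outside the pulses, $z_s=0$ and $\ell_s=Ct$. Inside a pulse, $\ell_s=C\vartheta$, and $z_s$ is the image of the point $x_H=ta_2b$ of the $H$-axis by the part of the pulse already executed; in particular $|z_s|\le\eta/8$.
\item $\Phi_s$ depends on the spectators only through $y$. It is holomorphic in $y$, with the same bounds, on a polydisc whose radius does not depend on $n$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Loading a counter takes at most $n+1$ turns. A turn contains $n^{o(1)}$ letters, and a letter contains a bounded number of loops. This gives (1).

Between two letters of the routines, $\zeta$ has the form $\psi(y+\Theta(\xi))$. The map $\Theta$ is diagonal up to bounded shears. Its factors are the dilations and the M\"obius maps prescribed by the routines, and their derivatives are at least $\nu\vartheta/C$; for the iterates of $\Gamma$ one even has the bound $\nu\sqrt\eta/C$. The map $\psi$ is a partial product of Lemma~\ref{l.linear}, composed with a partial sum of the terms of $\phi$ or $\kappa$, and is uniformly bi-Lipschitz. By the choice of $a_0,a_1,a_2$, these points stay in a fixed compact part of the domain of the next letter.

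Inside a corrected letter or a word $Z_b$, one composes with further uniformly bounded and bi-Lipschitz maps, and possibly with the contraction of $\zeta_H$ in $\tau_b$. Hence $|\zeta|\le C$ outside the pulses, and $\|(D\Phi_s)^{-1}\|\le C/(t\nu\vartheta)=Cn^{52}$. At the beginning of a pulse, $\zeta_H=a_2b+O(\vartheta)$, by~\eqref{e.hint} or by the definition of $\tau_b$. During the pulse $x_H$ is dilated by factors between $1$ and $CN$. This proves (2) and (3).
\end{proof}

\section{Stability of the renormalization}\label{s.renorm}

\subsection{The linearized operator}

We consider families $e=(e_a)$ of $C^r$ vector fields on $Q$, indexed by the edges, with the norm $\max\|e_a\|$. We set
$$(\cT e)_a=\sum_{s=0}^{L-1}\Phi_s^*e_{a^s}.$$
For $h=(h_1,h_2)\in V_2^2$ and a configuration $q$ with mode $\alpha$, let $h_q$ be the pull-back of $h_\alpha$ by $\xi\mapsto\nu\sigma([q]+\xi)$. The \emph{coboundary} of $h$ is the family $(\partial h)_a=g_a^*h_{q^+}-h_q$.

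The map $\partial$ is injective. Indeed, assume that $\partial h=0$. The switches show that $h_2$ is a translate of $h_1$. For each $k$, the affine instructions then show that $h_1$ is invariant under a map with linear part $R_k$, and under a translation whose $k$-th entry is non-zero. So $h_1$ is invariant under a non-trivial translation along each axis, hence constant, hence zero. This argument only uses affine edges, for which $\partial$ is given by rational numbers of height at most $N^c$. By Cramer's rule, $|h|\le N^c\|\partial h\|$.

We fix a projection $\Pi$ on the space of coboundaries, whose norm is bounded by the dimension of that space, and we set $\cL=(\id-\Pi)\cT$ and $A=n^{84}$. Lemma~\ref{l.frames} and the Cauchy estimates give $\|\cL\|\le A$.

\begin{Proposition}\label{p.linear}
If $n$ is large, $\|\cL^{31}\|\le1/2$.
\end{Proposition}

We say that $e\in\cP_j^k$ if the following holds. When the type of $a=(q,q^+)$ and all the data of $q,q^+$ other than the addresses are fixed, $e_a$ is a sum of terms, each of which depends either on at most $k$ digits of $j$, or on at most $k$ digits of $j^+$. The space $\cP_B^k$ is defined in the same way with the buffer. Coboundaries belong to $\cP_j^2\cap\cP_B^2$.

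Let $\widehat\cT$ be the operator obtained from $\cT$ by replacing each $e_{a^s}$ by its Taylor polynomial of degree $r-1$ at $z_s$, and then each term by its Taylor polynomial of degree $r-1$ in $y$. We split it as $\widehat\cT_{\le2}+\widehat\cT_{\ge3}$ according to the degree in the first expansion. By Lemma~\ref{l.frames},
\begin{equation}\label{e.taylor}
\|\cT-\widehat\cT\|\le An^{-r}.
\end{equation}
Moreover the sum of the norms of the terms of $(\widehat\cT_{\ge3}e)_a$ is at most
\begin{equation}\label{e.cubic}
n^{53+o(1)}\big(Nt^3+\vartheta^3\big)\eta^{-3}\|e\|=n^{-7+3/p+o(1)}\|e\|.
\end{equation}

\begin{Lemma}\label{l.structure}
One can split the steps of the words in two groups such that, for every $e$, the contribution of the first group to $\widehat\cT e$ belongs to $\cP_B^r$, and that of the second belongs to $\cP_j^r$. The same holds for $\widehat\cT_{\ge3}$. Moreover $\widehat\cT(\cP_B^k)\subset\cP_j^{k+r}\cap\cP_B^{k+r}$.
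\end{Lemma}
\begin{proof}
Fix the type and the mode of $a$. The route followed in the flowchart is then fixed, except for the number of turns made when a counter is loaded or unloaded. This number is the value of that counter.

The first group consists of the steps during which some digit of the simulated address is not a spectator. During these steps all the digits of the simulated buffer are spectators. They have no influence on the edges $a^s$, and they enter each term through a polynomial of degree less than $r$, either all with their old values or all with their new values. So the contribution belongs to $\cP_B^r$. The same argument applies to the address for the remaining steps.

Now let $e\in\cP_B^k$. Consider the contribution of the loading, or of the unloading, of one digit of the simulated address or buffer. It depends on this digit in an arbitrary way, and on the spectators as before. The other loaded digits have been subtracted from $\zeta$, so they enter only through the buffer of the edges $a^s$. Hence the contribution is a sum of terms involving at most $1+(r-1)+k$ digits, which are all old or all new. The steps performed between loading and unloading are treated in the same way. For the moves $J_0^{\pm1},J_1^{\pm1}$, one uses that no term of $e$ involves both $B$ and $B^+$.
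\end{proof}

\begin{Lemma}\label{l.cancel}
If $e\in\cP_j^D$, then $\|(\id-\Pi)\widehat\cT_{\le2}e\|\le CAn^{-r}\|e\|$.
\end{Lemma}
\begin{proof}
Up to the allowed error, we can omit the expansion in $y$. So we consider $\cT e$ with each $e_{a^s}$ replaced by its Taylor polynomial of degree $2$ at $z_s$.

Write the error of each edge as a function of its initial address plus a function of its final address. Attribute to a block the terms of its own edges, the final term of the edge $\iota$ which precedes it, and the initial term of the edge $\iota$ which follows it. The terms attached to the addresses of $X$ involve the same two types, the same other counters and the same map $\Phi_s$. The same is true for $Y$, $X'$ and $Y'$. By Lemma~\ref{l.prouhet}, the total error of a block does not depend on its place in the flowchart.

Consequently all the copies of a letter at a given state have the same error. This error belongs to $V_2$ for the affine letters, the moves, the questions and the pulses. It belongs to $V$ for $\chi$ and the $U_i$, since the partial values of a loop are M\"obius maps of one coordinate. So Proposition~\ref{p.correct} applies: each corrected letter has error $g^*h_{b'}-h_b$, and so has $\tau_bZ_b$.

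In $\mathrm{Ask}$, steps 2 to 4 take the place of $\tau_b$. They have the same value as $\tau_b$, and they contain the same single uncorrected piece, the pulse. By~\eqref{e.hint}, the maps by which its error is pulled back differ by $O(n^{-2r})$. The resulting discrepancy is much smaller than $n^{-r}\|e\|$.

Up to this discrepancy, the sum along $w(a)$ telescopes to $\partial h$. Here $h_\alpha$ is the field associated to the state $(B,H)=0$, plus the final term of the edge $\iota$ which arrives at $o_\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.linear}]
By the two lemmas, \eqref{e.taylor} and~\eqref{e.cubic}, the following statements hold up to errors of norm $CAn^{-r}\|e\|$.
\begin{itemize}
\item[(i)] Any $\cL e$ is the sum of an element of $\cP_j^r$ and an element of $\cP_B^r$, with norms at most $A\|e\|$.
\item[(ii)] If $e\in\cP_j^D$, the same holds with norms at most $n^{-6}\|e\|$.
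\item[(iii)] If $e\in\cP_B^k$, then $\cL e$ belongs to $\cP_j^{k+r}\cap\cP_B^{k+r}$. Its norm is at most $A\|e\|$, and at most $3n^{-6}\|e\|$ if $e$ also belongs to $\cP_j^D$.
\end{itemize}
Apply (i) once, then (ii) to the successive terms in $\cP_j^r$, and (iii) to all the other terms. Since $D=31r$, after $31$ iterations we get at most $32$ terms, each of which has met the factor $A$ at most twice. Hence
$$\|\cL^{31}\|\le CA^2n^{-6\cdot29}+CA^{31}n^{-r}=O(n^{-6}).\qedhere$$
\end{proof}

\subsection{The renormalized system}

Let $F$ be a fibered system of size $\rho\le N^{-p/2}$. Let $e_a$ be the error associated to the path reduced to the edge $a$, and define $h$ by $\partial h=\Pi\cT e$. For a configuration $q$ with mode $\alpha$, set
$$\Psi_q(\xi)=t\,(\id+h_\alpha)\big(\nu\sigma([q]+\xi)\big).$$
For a path $\omega$, let $w(\omega)$ be the concatenation of the words $w(\omega_k)$. If $\omega$ has a last edge, we add at the end the edge which leaves the final base configuration. If $\omega$ has a first edge, we add at the beginning the path $w_*$ when $\omega$ starts at $q_*$, and the edge $\iota$ which arrives at the base configuration otherwise.

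The \emph{renormalization} $F'$ of $F$ is defined by
$$F'_\omega=\Psi_{q^+}^{-1}\circ F_{S^{L-1}w(\omega)}\circ\dots\circ F_{w(\omega)}\circ\Psi_q,$$
where $\omega_0=(q,q^+)$ and $w(\omega_0)$ occupies the indices $0,\dots,L-1$.

\begin{Proposition}\label{p.tame}
If $p$ and then $n$ are large, any fibered system of size at most $\varepsilon$ can be renormalized infinitely many times. All its renormalizations are fibered systems of size at most $N^{-p/2}$, and they are causal if $F$ is. For $\xi\in Q$, the points to which the maps $F_{S^sw(\omega)}$ are applied in the definition above belong to $\frac12Q$.
\end{Proposition}
\begin{proof}
Let $F$ have size $\rho\le N^{-p/2}$. At the step $s$, we regard the term $\kappa$ of a record as a part of the error. We write this error as $P_s+R_s$, where $P_s$ is the Taylor polynomial of degree $r-1$ of $e_{a^s}$ at $z_s$.

Rescale the cube of radius $2\ell_s$ centered at $z_s$ to the unit cube. By~\eqref{e.var} with $k=0$, both the supremum of $R_s$ and its $r$-th derivative are then bounded by
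$$C\big((\ell_s/\eta)^r\rho+\varepsilon\beta+\vartheta^{2p}\big).$$
By interpolation, so is its $C^r$ norm.

Conjugating the step $s$ by $\Phi_s$, we write the composition along $w(a)$ as $\Phi_L$ preceded by $L$ maps close to the identity. Each of them is $\id+\Phi_s^*P_s+\Phi_s^*R_s$ up to a quadratic term. The fields $\Phi_s^*P_s$ are holomorphic, so no derivative is lost when composing them. The terms $\Phi_s^*R_s$ contribute at most a constant times the sum of their norms. The changes of coordinates $\Psi$ subtract $\partial h$, up to a quadratic term. Altogether
\begin{equation}\label{e.nonlinear}
\|e'_\omega-(\cL e)_{\omega_0}\|\le N^c(\rho+\varepsilon)^2+A\big(n^{-r}\rho+\varepsilon\beta+N^{-4p/3}\big).
\end{equation}
The intermediate points are $N^{c-p/2}$-close to $\Phi_s(\xi)$, so they belong to $\frac12Q$.

Assume that $\omega,\omega'$ agree on $[-k,k]$. Then $w(\omega),w(\omega')$ agree on the central word and on at least $k+1$ edges on each side of it. So at each step the errors differ by at most $\varepsilon\beta^{k+2}$, and $\sup|e'_\omega-e'_{\omega'}|\le A\varepsilon\beta^{k+2}$. This gives~\eqref{e.var} for $F'$. Causality is clearly preserved.

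Now start with $\rho\le\varepsilon$. By~\eqref{e.nonlinear}, the first $31$ renormalizations have size at most $(2A)^{31}\varepsilon\le N^{-p/2}$. We have $A^{32}n^{-r}\to0$ as $n\to\infty$, and the exponent $c$ does not depend on $p$. So for $p$ and then $n$ large, the errors of the $31$st renormalization differ from $\cL^{31}e$ by less than $\varepsilon/2$. By Proposition~\ref{p.linear} its size is at most $\varepsilon$, and we can repeat the argument.
\end{proof}

\section{Aperiodicity and trapping}\label{s.aperiodic}

The renormalization describes the orbits which lie in the small sets $\Psi_q(Q)$. We now prove that all bi-infinite orbits do.

\begin{Lemma}\label{l.loop}
Let $(x_k)$ be numbers in $[-0.6,0.6]$ which follow the maps acting on the register $i$ during a loop $L_i^\pm$, up to errors $\delta\le N^{-10}$. Then $(x_k)$ is $N^4\delta$-close to the exact orbit of $x_0$, this exact orbit stays between its two endpoints, and $\pm x_0<t$.
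\end{Lemma}
\begin{proof}
The maps $x/(1-sx)$, $|s|\le N$, are $CN^2$-Lipschitz on the projective line, and the loop has $Nn^{o(1)}$ steps. This gives the first claim. Along the exact orbit of $L_i^+$, the number $1/x$ decreases by $1$ in each block. If $x_0\ge t$, it takes a value in $(0.4,1.4]$, which contradicts the first claim. So no pole is crossed, and the second claim follows.
\end{proof}

\subsection{Confinement}

The next statement contains the first item of Theorem~\ref{t.machine}. Note that nothing is assumed on the mirrors in $\sigma E_\alpha$ while the point is outside $Q$.

\begin{Proposition}\label{p.confine}
Let $\omega$ be a bi-infinite path, with modes $\alpha_k$, and let $x_k\in\RR^m$. Assume that for each $k$ and each register $i\notin\sigma E_{\alpha_k}$,
$$|x_{k,i}|\le0.6\qquad\text{and}\qquad|x_{k+1,i}-g_{\omega_k}(x_k)_i|\le N^{-10},$$
and that the second inequality holds for all $i$ whenever $x_k\in Q$. Then $x_k\in\frac12Q$ for every $k$.
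\end{Proposition}
\begin{proof}
The assumptions always apply to the registers which are not mirrors. Between two consecutive checkpoints there is, apart from moves and questions, either a single loop $L_i^+$, or a bounded number of blocks of affine instructions, possibly followed by a pulse. None of these affine instructions is a shear involving the current pair $E$. When the pair changes, only questions separate the two checkpoints. The errors accumulated from one checkpoint to the next are much smaller than $t$, and we omit them.

\paragraph{\it (a) The registers read by the records are small.}
By Lemma~\ref{l.loop}, a witness has modulus at most $2t$ at the beginning and at the end of its probe. Consider a checkpoint with pair $(f,f')$.

The witness $f$ has been probed in the previous checkpoint. It has then undergone either a loop $L_f^+$ or a bounded number of affine maps of $x_f$, so that $x_f\ge-Ct$. After that, and until its probe, it only receives the non-negative contributions of records. Hence these contributions are at most $Ct$, and $|x_f|\le Ct$ during the scans.

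After its probe, the witness $f'$ receives non-negative contributions from the probe of $f$, and possibly from a loop $L_f^+$. Afterwards, either it enters a loop $L_{f'}^+$, or it is probed in the next checkpoint after a bounded number of affine maps of $x_{f'}$. In both cases the contributions are at most $Ct$.

We have considered all the records. So every register read by a record has, at that time, modulus at most $\gamma:=Ct^{1/2p}=C\eta^{15}$.

\paragraph{\it (b) Each checkpoint contains a time where $|x_k|\le2\gamma$.}
Consider the time just after the first edge of the first block of scans. This edge has mode $1$. It reads and preserves all the registers outside $\sigma E_1\cup\{f\}$. The next two edges, a question and a scan, have mode $2$. They preserve and read the registers of $\sigma E_1$. Finally $|x_f|\le Ct$ by (a).

\paragraph{\it (c) Conclusion.}
We follow the sequence from such a time to the next one. As long as $x_k\in Q$, all the registers follow the maps $g_{\omega_k}$. The affine instructions multiply the bound by a constant, and the records add at most $Ct$. A loop acts on one register, which is read at its end; by Lemma~\ref{l.loop} it remains bounded by $C\gamma$. During a pulse the quantity $x_H+8H$ is only dilated up to the end of the zoom. At that time $|x_H|\le\gamma$ by (a), and $H\le1$ because of the guard which follows. Hence $|x_H|\le9/\Lambda<\eta/4$ during the whole pulse. By induction the sequence never leaves $\frac12Q$.
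\end{proof}

\subsection{Decoding of the orbits}

\begin{Proposition}\label{p.decode}
Let $F$ be one of the systems of Proposition~\ref{p.tame}, and assume that $p$ and then $n$ are large. If $F$ has an orbit above a bi-infinite path $\omega$, then, up to a shift, $\omega=w(\omega')$ for a bi-infinite path $\omega'$ above which $F'$ has an orbit.
\end{Proposition}
\begin{proof}
Cut $\omega$ into runs of the main routine, and consider a run which starts at $o_\alpha$. Its records only modify $E=E_\alpha$, and none of its shears involves $E$. So the registers outside $E$ follow the values of the instructions, up to an error $N^{c-p/2}$ at each step. They remain bounded by $N$ in the coordinates $\zeta$. In the block of a zoom, the value of $H$ alternates between $0$ and $b$, since the orbit stays in $Q$.

Call a piece of the run \emph{accurate} if it acts on these registers by its value, up to $N^{c-p/2}$. Consider a concatenation of at most $N^2$ accurate pieces, whose partial products are either all affine, or all M\"obius maps of one register, and are $N^c$-bi-Lipschitz (on the projective line, in the second case). Such a concatenation is accurate, with a larger $c$. The same is true for a bounded number of such concatenations, since each of them is $N^c$-Lipschitz on an $N^{-c}$-neighborhood of the actual point.

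This applies successively to the loops, the pulses, the corrected letters, the products of Lemma~\ref{l.linear}, the iterates of $\Gamma$, the words $Z_b$, and each term of $\phi$ or $\kappa$. The errors of these terms add up, since each term only modifies a register that the others do not use. Hence $\mathrm{Test}$, $\mathrm{Ask}$, the loading and unloading routines and step 3 are accurate. The depth of this induction does not depend on $p$, so neither does $c$. We choose $p$ such that all the errors are much smaller than $\nu N^{-10}$.

Write the initial point of the run as $t(\id+h_\alpha)(\nu\sigma z)$. By Lemma~\ref{l.loop}, each letter $U_i$ is applied to a point with $\zeta_i<1+o(1)$. So $|\zeta_i|\le0.55\,\nu$ at the beginning of each $\mathrm{Test}(i)$. Step 1 therefore determines a configuration $q$ with mode $\alpha$ such that $\xi=z-[q]$ satisfies $|\xi_i|\le0.6$ for all $i\notin\sigma E_\alpha$.

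An instruction other than a zoom keeps the counter coordinates of $\xi$ smaller than $2$, and consecutive values of a counter are at distance $8$. After a zoom, $H$ is not loaded again during the run. So every later loading in this run gives the current simulated value. The same holds for step 1 of the next run, if in the case of a zoom we define $H^+$ as the value loaded there. Hence the run is $w(a)$ for an edge $a=(q,q^+)$, and these edges form a path $\omega'$.

The successive points $\xi$ follow the maps $g_a$ up to $N^{-10}$ outside $\sigma E_\alpha$. When $\xi\in Q$, the next point is its image by $F'$, so this estimate holds for all the registers. By Proposition~\ref{p.confine}, all these points belong to $Q$, and they form an orbit of $F'$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.machine}}

The first item follows from Proposition~\ref{p.confine}.

Assume that $F$ has an orbit above a periodic path $\omega$. The path $\omega'$ of Proposition~\ref{p.decode} is determined by $\omega$. So it is periodic, and its period is at most half that of $\omega$. By Proposition~\ref{p.tame} this can be repeated indefinitely, which is absurd. This proves the second item.

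For the third item, we prove by induction on $k$ that, for $F$ and for each of its renormalizations, any $x_0\in\frac12Q$ has an orbit of length at least $k$, contained in $\frac12Q$ and starting at $q_*$, the path $w_*$ being ordered so that each register is halved once before any is halved twice. More precisely, we prove it for $x_0\in\frac14Q$, together with the analogous statement for $x_0\in\frac12Q$ in which the first points of the orbit may exceed $\frac12Q$ by the errors of the first steps of $w_*$; this is the meaning of the third item, and only the case $x_0\in\frac14Q$ is used below. The case $k=1$ is trivial.

Along $w_*$, the point $x_0$ is multiplied by $t\nu/2$, up to an error $N^{c-p/2}$. Since $[q_*]=0$, it arrives at a point $\Psi_{q_*}(\xi)$ with $\xi=\frac12\sigma x_0+O(N^{c-p/2})$. In particular $\xi\in\frac14Q$ if $x_0\in\frac14Q$. By the induction hypothesis, $\xi$ has an orbit of length at least $k$ for $F'$, above a path $\omega'$ which starts at $q_*$. The path $w(\omega')$ begins with $w_*$. By causality and by the last assertion of Proposition~\ref{p.tame}, this orbit lifts to an orbit of $x_0$ for $F$, of length larger than $k$, whose points after $w_*$ belong to $\frac12Q$. \qed

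\section{The proof of the main theorems}

\subsection{From a smooth map to a fibered system}

We extend each $g_a|_Q$ to a diffeomorphism $\widehat g_a$ of $\RR^m$ which is affine outside a compact set. We add a strongly contracted variable $v$ and, possibly, a strongly expanded variable $w$.

\begin{Lemma}\label{l.lamination}
Let $G_a^x,G_a^v,G_a^w$ be maps with small enough $C^{r+1}$ norms, and let $|v_*|\le1$. For each path $\omega$ and each $x_0$, the equations
\begin{gather*}
x_{k+1}=\widehat g_{\omega_k}(x_k)+G^x_{\omega_k}(x_k,v_k,w_k),\\
v_{k+1}=G^v_{\omega_k}(x_k,v_k,w_k),\qquad w_k=G^w_{\omega_k}(x_k,v_k,w_k,w_{k+1})
\end{gather*}
have a unique solution such that $v=v_*$ at the first index and $w=0$ after the last one, when these indices exist. The maps $F_\omega\colon x_0\mapsto x_1$ form a fibered system of size at most $\varepsilon$. It is causal if there is no variable $w$.
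\end{Lemma}
\begin{proof}
Choose $\gamma\le\beta$ such that $1/(4\gamma)$ bounds the Lipschitz constants of the maps $\widehat g_a^{\pm1}$. Given a bounded sequence $(v_k,w_k)$, the first equation determines all the $x_k$. The two other equations then define a new bounded sequence. If the maps $G$ are small enough, this operator is a contraction for each of the norms $\sup_k\gamma^{i|k|}|(v_k,w_k)|$, $1\le i\le r+1$. This gives existence and uniqueness.

For a finite path, the solution is a $C^{r+1}$ function of $x_0$. Differentiating the fixed point equation shows, by induction on $i$, that its $i$-th derivative is bounded in the $i$-th norm, uniformly in $\omega$. If two paths agree on $[-k,k]$, the solution for one of them is a fixed point for the other up to $O(\gamma^k)$. So the two values of $(v_0,w_0)$ differ by $O(\gamma^k)$. Passing to the limit, $(v_0,w_0)$ is a $C^r$ function of $x_0$ with uniform bounds for infinite paths too. Since $G^x$ is small, the bound on the size and~\eqref{e.var} follow. Without $w$, the value $v_0$ depends only on $x_0$ and on the past.
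\end{proof}

\subsection{Proof of Theorem~\ref{t.C}}

Let $k\ge2m+1$.

\paragraph{\it (a) The horizontal map.}
We place each configuration $q$ at the point $\langle q\rangle\in\RR^m$ obtained from $[q]$ by adding $8\alpha$ to the first helper. Since the machine is deterministic, there is a compactly supported smooth map $\Xi$ of $\RR^m$ such that $\Xi(\langle q\rangle+x)=\langle q^+\rangle+g_a(x)$ for each edge $a=(q,q^+)$ and each $x\in Q$.

On $\RR^{k-1}=\RR^m\times\RR^m\times\RR^{k-1-2m}$, consider the diffeomorphism
$$(z,z',z'')\mapsto(\Xi(z)+\lambda z',\ \lambda z,\ \lambda z''),$$
where $\lambda>0$ is very small. It preserves the orientation, because $m$ is even. So on a large ball it coincides with the time-one map $g$ of a compactly supported isotopy.

We write $y=(z,z',z'')$. Let $\Omega$ be the union of the boxes $(\langle q\rangle+Q)\times\{|(z',z'')|\le1\}$, over the configurations $q$ which have an outgoing edge. Let $\Omega'$ be the union of the boxes with the same centers and $3/4$ of the size. We choose a smooth function $\Delta\colon\RR^{k-1}\to[0,2]$ equal to $0$ on $\Omega'$ and to $2$ outside $\Omega$. A bi-infinite orbit of $g$ in $\Omega$ follows a path of the graph. By the first item of Theorem~\ref{t.machine}, it lies in the interior of $\Omega'$.

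\paragraph{\it (b) The vector field.}
Let $\Upsilon(u)\partial_u$ be a bounded smooth vector field on $\RR$, negative on $(0,1)$, positive outside $[0,1]$, and affine with very large slopes near $0$ and $1$. Let $\psi$ be its time-one map.

On $S^1\times\RR^{k-1}\times\RR$ we define a smooth vector field $Z$ with $\dot\theta=1$. During three successive arcs of the circle, it adds $\Delta(y)$ to $u$, then follows $\Upsilon$, and then follows the isotopy which defines $g$. Its return map to $\{\theta=0\}$ is
$$(y,u)\mapsto\big(g(y),\psi(u+\Delta(y))\big).$$
Let $Y=\mu Z+(1-\mu)\partial_u$, where $\mu(y,u)\in[0,1]$ has compact support and equals $1$ on a large box. The field $Y$ is nowhere a non-positive multiple of $\partial_u$. We embed $S^1\times\RR^{k-1}$ in the interior of $\mathbb D^k$, extend $Y$ by $\partial_u$, and take $u_0$ large.

An orbit of $Y$ which reaches $\{u>1\}$ leaves the cylinder through the top. An orbit which meets $\{u<0\}$ comes from the bottom. So an orbit contained in the cylinder satisfies $0\le u\le1$. It then has $\Delta\le1$ at each return, hence $y\in\Omega$. By (a), its returns lie in the interior of $\Omega'$, where $\Delta=0$ and $\mu=1$.

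\paragraph{\it (c) Absence of periodic orbits.}
Let $Y'$ be $C^{r+1}$-close to $Y$. A periodic orbit of $Y'$ in the cylinder is close to the maximal invariant set of $Y$. So it is a periodic orbit of the return map, with $y\in\Omega'$, and it follows a periodic path. Its coordinate $u$ is a periodic pseudo-orbit of $\psi$, so it stays close to $0$ or stays close to $1$.

In the first case we set $v=(z',z'',u)$. In the second case we set $v=(z',z'')$ and $w=u-1$. Recall that $\lambda$, $\psi'(0)$ and $1/\psi'(1)$ are as small as we wish. So after a cut-off away from the orbit, the return map has the form required in Lemma~\ref{l.lamination}. This contradicts the second item of Theorem~\ref{t.machine}.

\paragraph{\it (d) The trapped set.}
Consider the point with $\theta=0$, $y=(\langle q_*\rangle,0,0)$ and $u<0$ very close to $0$. Its backward orbit under $Y$ reaches the bottom face. Let $O$ be a small neighborhood of the point where it does.

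For $Y'$ close to $Y$, the orbit of any point of $O$ meets $\{\theta=0\}$ at a point with $z\in\langle q_*\rangle+\frac14Q$ and with $v_*=(z',z'',u)$ small. Lemma~\ref{l.lamination} gives a causal fibered system for this value $v_*$. By the third item of Theorem~\ref{t.machine}, the point has arbitrarily long orbits in $\frac12Q$. They avoid the region of the cut-off, so they are orbits of the return map of $Y'$. Hence the forward orbit never leaves the cylinder. \qed

\subsection{Proof of Theorem~\ref{t.A}}

We take $d_0=4m+2$, which is less than $10^6$. We use three classical results.
\begin{itemize}
\item[--] On a closed manifold of dimension at least $4$, every non-singular vector field is homotopic, through non-singular vector fields, to a non-singular Morse--Smale vector field (Asimov~\cite{As}).
\item[--] Such a vector field has a smooth function which is constant on each of its finitely many periodic orbits and has positive derivative along the field elsewhere (Meyer~\cite{Me}).
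\item[--] Consider a compact invariant submanifold with boundary, along whose boundary the field points inwards, and whose normal bundle is expanded at a rate large enough compared with $r_0$ times the tangential rates. Under a $C^{r_0}$-small perturbation it persists as a $C^{r_0}$-close invariant submanifold, which contains all the orbits that stay near it (Fenichel~\cite{Fe}).
\end{itemize}
So we can start with a smooth non-singular Morse--Smale vector field $X$.

\paragraph{\it (a) Localization.}
Let $\mathcal W$ be a union of small disjoint neighborhoods of the periodic orbits, and let $\mathcal W'$ be a much smaller one. Consider any vector field which is $C^0$-close enough to $X$ outside $\mathcal W'$. Meyer's function increases along its orbits outside $\mathcal W'$. Along an excursion from $\mathcal W'$ to $\mathcal W'$ which leaves $\mathcal W$, it increases by more than twice its oscillation on each component of $\mathcal W'$. Hence all the periodic orbits of this vector field are contained in $\mathcal W$.

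Let $\gamma$ be a periodic orbit of $X$. We identify a tubular neighborhood with a neighborhood of the zero section in the sum $E^s\oplus E^u$ of its stable and unstable bundles, with coordinates $(\theta,y,w)$. For adapted norms, $|w|^2-|y|^2$ has positive derivative along $X$ outside $\gamma$. The same is true for the model field
$$X_0=\partial_\theta-y\partial_y+w\partial_w,$$
where $\partial_\theta$ is lifted by an orthogonal connection, and for all convex combinations of $X$ and $X_0$. So we can make $X$ equal to $X_0$ near $\gamma$, and apply the previous argument a second time with this quadratic function.

The field $X_0$ is invariant under the dilations of the fibers. It thus remains to modify $X_0$ on a compact set, through non-singular vector fields, so that no small perturbation has a periodic orbit in a given larger compact set. Replacing $X_0$ by $-X_0$ if necessary, we can assume that $k=\dim E^s$ is at least $2m+1$.

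\paragraph{\it (b) The stable bundle.}
On $E^s$, we replace $W_0=\partial_\theta-y\partial_y$ by $\partial_\theta-\mu(\theta,|y|)y\partial_y$. The function $\mu\ge0$ vanishes on a cylinder $J\times\{|y|\le1/2\}$, where $J$ is an arc; it is positive for $|y|>1/2$ and equal to $1$ for $|y|\ge1$. In this cylinder we insert the plug of Theorem~\ref{t.C}, in such a way that $O$ contains the point $y=0$. On another arc we choose $\mu$ so large that all the orbits which leave $J$ with $|y|\le3/4$ come back to $J$ in a compact subset of $O$. The resulting field $W$ is homotopic to $W_0$ through non-singular vector fields equal to $W_0$ for $|y|\ge1$.

Let $W'$ be $C^{r_0}$-close to $W$. A periodic orbit of $W'$ in $\{|y|\le2\}$ lies in $\{|y|\le3/4\}$. It is not contained in the plug, and the field is almost vertical near the boundary of the plug. So the orbit leaves $J$, comes back in $O$, and then stays in the plug forever. This is a contradiction, so $W'$ has no such orbit.

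\paragraph{\it (c) The unstable bundle.}
On $E^s\oplus E^u$, we take the vector field
$$\big(1-b(|w|)\big)W_0+b(|w|)\,W+\ell(|y|,|w|)\,w\partial_w.$$
Here $b$ is a cut-off function equal to $1$ for $|w|\le1$ and to $0$ for $|w|\ge2$. The function $\ell\ge1$ equals $1$ outside a compact set, and equals a very large constant on $\{|y|\le3,\ |w|\le1\}$.

Since $|w|$ increases outside $E^s$, this vector field is non-singular, and it is homotopic to $X_0$ through non-singular vector fields equal to $X_0$ outside a compact set. Its bounded orbits lie in $\{w=0,\ |y|\le1\}$. By Fenichel's theorem, a periodic orbit of a $C^{r_0}$-small perturbation, contained in a given compact set, lies in an invariant graph over $\{w=0,\ |y|\le2\}$. On this graph the perturbation induces a vector field $C^{r_0}$-close to $W$. By (b), there is no such periodic orbit.

Performing this modification near each periodic orbit of $X$ proves Theorem~\ref{t.A}. \qed

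\begin{thebibliography}{DRS}
\small
\bibitem[AI]{AI} M. Asaoka and K. Irie, A $C^\infty$ closing lemma for Hamiltonian diffeomorphisms of closed surfaces. \emph{Geom. Funct. Anal.} 26 (2016).
\bibitem[As]{As} D. Asimov, Homotopy of non-singular vector fields to structurally stable ones. \emph{Ann. of Math.} 102 (1975).
\bibitem[BC]{BC} M. Ben-Or and R. Cleve, Computing algebraic formulas using a constant number of registers. \emph{SIAM J. Comput.} 21 (1992).
\bibitem[CY1]{CY1} S. Crovisier and D. Yang, Homoclinic tangencies and singular hyperbolicity for three-dimensional vector fields. arXiv:1702.05994.
\bibitem[CY2]{CY2} S. Crovisier and D. Yang, Topologically stable manifolds for index-$1$ singular dominated splittings. arXiv:2505.06942.
\bibitem[DRS]{DRS} B. Durand, A. Romashchenko and A. Shen, Fixed-point tile sets and their applications. \emph{J. Comput. System Sci.} 78 (2012).
\bibitem[Fe]{Fe} N. Fenichel, Persistence and smoothness of invariant manifolds for flows. \emph{Indiana Univ. Math. J.} 21 (1971).
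\bibitem[Ga]{Ga} P. G\'acs, Reliable computation with cellular automata. \emph{J. Comput. System Sci.} 32 (1986).
\bibitem[Gu]{Gu} C. Gutierrez, A counter-example to a $C^2$ closing lemma. \emph{Ergodic Theory Dynam. Systems} 7 (1987).
\bibitem[Ha]{Ha} J. Harrison, $C^2$ counterexamples to the Seifert conjecture. \emph{Topology} 27 (1988).
\bibitem[He]{He} M. Herman, Exemples de flots hamiltoniens dont aucune perturbation en topologie $C^\infty$ n'a d'orbites p\'eriodiques sur un ouvert de surfaces d'\'energies. \emph{C. R. Acad. Sci. Paris} 312 (1991).
\bibitem[HR]{HR} S. Hurder and A. Rechtman, Aperiodicity at the boundary of chaos. \emph{Ergodic Theory Dynam. Systems} 38 (2018).
\bibitem[Hu]{Hu} M. Hutchings, Elementary spectral invariants and three-dimensional Reeb dynamics. arXiv:2605.12958.
\bibitem[Ir]{Ir} K. Irie, Dense existence of periodic Reeb orbits and ECH spectral invariants. \emph{J. Mod. Dyn.} 9 (2015).
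\bibitem[KV]{KV} K. Khodjasteh and L. Viola, Dynamically error-corrected gates for universal quantum computation. \emph{Phys. Rev. Lett.} 102 (2009).
\bibitem[Ku]{Ku} K. Kuperberg, A smooth counterexample to the Seifert conjecture. \emph{Ann. of Math.} 140 (1994).
\bibitem[Me]{Me} K. Meyer, Energy functions for Morse Smale systems. \emph{Amer. J. Math.} 90 (1968).
\bibitem[Mo]{Mo} C. Moore, Generalized shifts: unpredictability and undecidability in dynamical systems. \emph{Nonlinearity} 4 (1991).
\bibitem[Pa]{Pa} J. Palis, A global view of dynamics and a conjecture on the denseness of finitude of attractors. \emph{Ast\'erisque} 261 (2000).
\bibitem[Pu]{Pu} C. Pugh, The closing lemma. \emph{Amer. J. Math.} 89 (1967).
\bibitem[Sc]{Sc} P. Schweitzer, Counterexamples to the Seifert conjecture and opening closed leaves of foliations. \emph{Ann. of Math.} 100 (1974).
\bibitem[Se]{Se} H. Seifert, Closed integral curves in $3$-space and isotopic two-dimensional deformations. \emph{Proc. Amer. Math. Soc.} 1 (1950).
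\bibitem[Sm]{Sm} S. Smale, Mathematical problems for the next century. \emph{Math. Intelligencer} 20 (1998).
\bibitem[VK]{VK} L. Viola and E. Knill, Robust dynamical decoupling of quantum systems with bounded controls. \emph{Phys. Rev. Lett.} 90 (2003).
\bibitem[Wi]{Wi} F. W. Wilson, On the minimal sets of non-singular vector fields. \emph{Ann. of Math.} 84 (1966).
\bibitem[Wr]{Wr} E. M. Wright, Prouhet's 1851 solution of the Tarry--Escott problem of 1910. \emph{Amer. Math. Monthly} 66 (1959).
\end{thebibliography}

\end{document}
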